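\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate,hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}
\theoremstyle{plain}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\def\A{\mathbb{A}}\def\B{\mathbb{B}}\def\D{\mathbb{D}}\def\G{\mathbb{G}}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\M{\mathbf{M}}\def\R{\mathbf{R}}
\def\cA{\mathcal{A}}\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}\def\cL{\mathcal{L}}\def\cO{\mathcal{O}}\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}\def\cV{\mathcal{V}}\def\cW{\mathcal{W}}\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}\def\Gh{\widehat{\mathbb{G}}}\def\ep{\epsilon}
\def\dR{\mathrm{dR}}\def\Hod{\mathrm{Hod}}\def\Spa{\operatorname{Spa}}
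\def\GL{\mathrm{GL}}\def\Mat{\mathrm{Mat}}\def\MIC{\mathrm{MIC}}
\def\Loc{\mathrm{Loc}}\def\RH{\mathrm{RH}}\def\id{\mathrm{id}}

\title{A convergent $p$-adic Riemann--Hilbert correspondence\\ and its moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth adic space over a perfectoid base, lifted to a neighbourhood of the divisor $t=0$ of the Fargues--Fontaine curve. We prove that local systems over the ring of germs of functions along this divisor are equivalent to integrable $t$-connections twisted by a canonical $\mu_{p^\infty}$-gerbe on the cotangent bundle. The same holds over $\B_\dR^+$ and its quotients. No smallness is assumed.

For proper $X$ we deduce that Yu's moduli stacks of local systems and of connections become isomorphic over an \'etale cover of the Hitchin base. Since the correspondence converges, it can also be evaluated at $t\neq0$. For a projective variety over a $p$-adic field, this gives a rigid analytic \'etale correspondence between the space of $p$-adic representations of the geometric fundamental group and the moduli space of flat connections.
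\end{abstract}

\tableofcontents

\section{Introduction}

On a smooth complex projective variety, taking monodromy identifies flat bundles with representations of the fundamental group. Simpson \cite{Sim94} showed that this identification is an isomorphism of complex analytic moduli spaces. The analytic input is that the Taylor series of a flat connection converges.

In $p$-adic geometry the role of $2\pi i$ is played by Fontaine's element $t$, and one expects $\B_\dR^+$-local systems to correspond to $t$-connections. Yu \cite{Yu} formulated this as a conjecture and proved it for the \'etale sheaves of isomorphism classes. He also constructed the moduli stacks of the two sides and asked for a comparison between them. Two difficulties separate these results from an analogue of Simpson's theorem. First, the Taylor series of a $t$-connection diverges unless its Higgs field is small. Second, $\B_\dR^+$ is a ring of formal series in $t$. Even a solution of the conjecture would therefore not give an analytic map to the moduli space of flat connections, because $t$ cannot be given a non-zero value.

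This paper removes both difficulties. We construct a correspondence without smallness which converges in $t$. We then use it to compare Yu's stacks and to construct an analytic Riemann--Hilbert map.

\subsection{Earlier work on the geometric correspondence}

Modulo $t$, the problem is the $p$-adic Simpson correspondence of Faltings \cite{Fal} and Abbes--Gros--Tsuji \cite{AGT}. Heuer \cite{Heu25} proved it for smooth proper rigid spaces, after choosing an exponential. For curves, Heuer and Xu \cite{HX} showed that the two moduli stacks of \cite{HeuM} are twists of each other over the Hitchin base. The twist is in general non-trivial, already in rank one \cite{Heu24}. Bhatt and Zhang found the canonical form of the correspondence, in which Higgs bundles are twisted by a $\G_m$-gerbe on the cotangent bundle, the Simpson gerbe; see \cite[\S4]{Bha}, and also \cite{RC,ALRS}.

Over $\B_\dR^+$, Liu and Zhu \cite{LZ} treated $p$-adic local systems defined over a finite extension of $\Q_p$, whose Higgs fields are nilpotent. Liu, Ma, Nie, Qu and Wang \cite{LMNQW} identified the Hitchin-small parts of Yu's stacks when there is a liftable semistable model. They raise the question of the whole stacks, and record an announcement of Heuer--Petrov--Vologodsky on $C$-points. Bhatt \cite[\S5]{Bha} sketches a $\B_\dR^+$-deformation of the Bhatt--Zhang equivalence for partially proper spaces over a perfectoid field, as part of work in progress with Heuer, Petrov and Vologodsky. For convergent coefficients, Chen, Liu, Wang, Yu and Zhu \cite{CLWYZ} proved a correspondence over Robba rings, again for small objects on a liftable semistable model.

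\subsection{The convergent Riemann--Hilbert correspondence}

Let $C$ be a complete algebraically closed extension of $\Q_p$, and let $\xi$ generate the kernel of Fontaine's map $\theta$. For an affinoid perfectoid $Y=\Spa(R,R^+)$ over $C$ and $m\geq2$, put
\[
\A^{(m)}(Y)=\A_{\inf}(R^+)[\xi/p^m]^{\wedge}_p,\qquad
\B^{(m)}(Y)=\A^{(m)}(Y)[1/p],\qquad
\B_\dagger(Y)=\varinjlim_m\B^{(m)}(Y).
\]
Thus $\B_\dagger(Y)$ is the ring of germs of functions along $t=0$ on the Fargues--Fontaine curve. Rings of this kind appear in Tsuji's Higgs crystals \cite[Ch.~IV]{AGT} and in \cite{Wie}. We also put $\B_\alpha=\B_\dR^+/t^\alpha$ for $\alpha\geq1$ and $\B_\infty=\B_\dR^+$. We agree that $\alpha+1=\alpha$ and $t^\alpha=0$ for $\alpha\in\{\infty,\dagger\}$.

Let $S$ be affinoid perfectoid over $C$. Let $\cX$ be smooth over $\B_{\alpha+1}(S)$, with fibre $X$ at $t=0$. For $\alpha=\dagger$ this means a germ along $X$, and for $\alpha=\infty$ a compatible system. A \emph{$t$-connection} is a vector bundle $E$ on $\cX/t^\alpha$ with an integrable connection $E\to E\otimes\Omega_{\cX}\{-1\}$, where $\{-1\}$ denotes the twist by $t^{-1}$. Its reduction modulo $t$ is a Higgs bundle, whose eigenvalues form a closed subset $Z(E)$ of the twisted cotangent bundle.

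The lift $\cX$ determines a $\mu_{p^\infty}$-gerbe $\cG$ on this cotangent bundle. We will show that locally constant functions on $Z(E)$ act on $E$ by horizontal endomorphisms. Hence $t$-connections can be twisted by $\cG$. We write $\MIC^\cG(X)$ for the resulting category (Definition \ref{def:twisted}).

\begin{theo}\label{thm:RH}
For $\alpha\in\{1,2,\dots,\infty,\dagger\}$ there is a canonical equivalence
\[
\RH:\{\text{finite locally free $\B_\alpha$-modules on $X_v$}\}\ \cong\ \MIC^\cG(X).
\]
It preserves ranks, exact sequences and tensor products. It commutes with pull-back along morphisms of lifts, with base change in $S$, and with reduction of the coefficients.
\end{theo}

The twist is trivial \'etale locally on $X$, which is why it is invisible in \cite[Theorem 1.1]{Yu}. On a proper space it can be removed by the choices used in \cite{Fal,Heu25}.

\begin{cor}\label{cor:proper}
Let $S=\Spa C$ and let $X$ be proper and connected. Choose a $\B_2(C)$-point of $\cX$ and a continuous homomorphism $\mathrm{Exp}:C\to1+\mathfrak m_C$ with $\log\circ\,\mathrm{Exp}=\id$. Then finite locally free $\B_\alpha$-modules on $X_v$ are equivalent to untwisted $t$-connections, compatibly with exact sequences and tensor products.
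\end{cor}

\begin{rmk}
For $\alpha=\infty$ these are forms of \cite[Conjecture 1]{Yu}. In view of the works above, we claim no priority for $\alpha=1$, nor for $S=\Spa C$ and $\alpha\neq\dagger$. What we add is the convergence, and a proof that works over perfectoid bases and with arbitrary rigid analytic parameters (Theorem \ref{thm:general}). The next two theorems depend on these features. We expect that $\cG$ induces the Simpson gerbe up to sign, but we neither prove nor use this.
\end{rmk}

\subsection{Moduli spaces}

Let $\cX$ be smooth over $\B_{\alpha+1}(C)$ with $X$ proper, and fix a rank $r$. Following \cite{Yu}, let $\M_{\B_\alpha}$ send an affinoid perfectoid $S$ to the groupoid of rank $r$ locally free $\B_\alpha$-modules on $X_{S,v}$. Let $\M_{\dR,\alpha}$ send $S$ to the groupoid of rank $r$ $t$-connections on $\cX_S$. Both map to the Hitchin base
\[
\cA=\bigoplus_{i=1}^rH^0\big(X,\mathrm{Sym}^i(\Omega_X\{-1\})\big)\otimes\G_a .
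\]
Each $a\in\cA(S)$ has a spectral cover $Z_a$. Let $\cP\to\cA$ be the Picard stack of $\mu_{p^\infty}$-torsors on $Z_a$. It acts on $\M_{\dR,\alpha}$ by twisting. Let $\cH\to\cA$ be the stack of trivializations of $\cG$ on $Z_a$.

\begin{theo}\label{thm:moduli}
The stack $\cH$ is a $\cP$-torsor, and it has a section over an \'etale cover $\cA'\to\cA$. For $\alpha\in\{1,2,\dots,\infty,\dagger\}$ there is a canonical isomorphism
\[
\cH\times^{\cP}\M_{\dR,\alpha}\ \cong\ \M_{\B_\alpha}.
\]
In particular $\M_{\dR,\alpha}\times_\cA\cA'\cong\M_{\B_\alpha}\times_\cA\cA'$. The torsor $\cH$ depends only on $\cX/t^2$.
\end{theo}

This holds over the whole Hitchin base, in every dimension, and without an integral model.

\subsection{The analytic Riemann--Hilbert map}

Let $K/\Q_p$ be finite and $C=\widehat{\overline K}$. Let $X_0$ be a smooth projective geometrically connected $K$-variety with a rational point $x_0$, and put $\Pi=\pi_1(X_{0,C},x_0)$. Let $\R_\Hod\to\A^1$ be the algebraic stack of rank $r$ bundles with integrable $\lambda$-connection on $X_0$, framed at $x_0$. Dividing by $\lambda$ identifies each fibre over $\lambda\neq0$ with Simpson's space $\R_\dR$ of framed flat bundles.

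The spaces $\cD^{(m)}=\Spa\B^{(m)}(C)$ are shrinking discs around $t=0$ in the Fargues--Fontaine curve. For large $m$ they lie over $K$, and $t$ maps them to $\A^1$. The residue field $C_y$ of a classical point $y$ is a complete algebraically closed extension of $K$.

Let $V_0$ be any affinoid over $\Q_p$, possibly singular or non-reduced, and let $\rho:\Pi\to\GL_r(\cO(V_0))$ be continuous. We call $\rho$ \emph{universal} if, at every point $z\in V_0(C)$, the completion of $V_{0,C}$ represents the continuous lifts of $\rho_z$ to Artinian local $C$-algebras. The basic examples are the affinoid open subsets of the generic fibres of framed deformation rings. Up to conjugation, these contain every continuous representation of $\Pi$ over $C$.

\begin{theo}\label{thm:analytic}
For $m\gg0$ there is a surjective \'etale morphism $\cV\to V_0\times\cD^{(m)}$ on which the correspondence defines an analytic morphism
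\[
\RH:\cV\longrightarrow\R_\Hod\times_{\A^1}\cD^{(m)}
\]
over $\cD^{(m)}$. If $\rho$ is universal, then $\RH$ is \'etale. In that case, for every classical point $y\in\cD^{(m)}$ with $t(y)\neq0$, we obtain \'etale morphisms of rigid spaces
\[
V_{0,C_y}\longleftarrow\cV_y\longrightarrow\R_{\dR,C_y}^{\mathrm{an}},
\]
of which the first is surjective.
\end{theo}

This is a $p$-adic analogue of Simpson's analytic isomorphism. Unlike the complex map, it extends analytically across $t=0$, where it gives a $p$-adic Simpson correspondence. The size of the disc depends on $\rho$, and we do not determine the image of $\RH$.

\begin{ex}
The following illustration is not used later. For a Tate curve $\G_m/q^\Z$, put $\omega=t^{-1}\log([q^\flat]/q)\in\B_\dagger(C)$. Consider a character whose values on the deck transformations $T^\flat\mapsto\ep T^\flat$ and $T^\flat\mapsto q^\flat T^\flat$ are principal units $c_1$ and $c_2$. It is sent to the connection $d+t^{-1}\log(c_1)\,dT/T$ on the line bundle with multiplier $c_2\exp(-\omega\log c_1)$. This is the classical formula with $2\pi i$ replaced by $t$. The exponential is defined only up to $\mu_{p^\infty}$, which accounts for the \'etale cover.
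\end{ex}

\subsection{Parallel transport without smallness}

Let $f,g$ be two maps to $\cX$ that agree modulo $t$, and write $g=f+tv$ in coordinates. The isomorphism $g^*E\cong f^*E$ ought to be $\exp(\sum v_i\nabla_i)$, and this series usually diverges. However, the joint spectrum of the operators $\nabla_i$ lies arbitrarily close to $Z(E)$ once $t$ is small. It is therefore enough to choose a branch of the function $\exp(\sum v_i\eta_i)$ on $Z(E)$ and to apply holomorphic functional calculus. Two branches differ by a locally constant root of unity, and $\cG$ records this ambiguity. Section \ref{sec:transport} carries this out.

The torsor of lifts that we use is the Higgs--Tate torsor of \cite{AGT}. The idea of exponentiating it on the spectral cover comes from \cite{Fal,Heu25,HX}. The decompletion in Section \ref{sec:found} is the Tate--Sen method, as in \cite{BC,Yu,CLWYZ}.

\subsection{Notations}

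\noindent(1) We fix $\ep=(1,\zeta_p,\dots)$ and take $t=\log[\ep]$ and $\xi=([\ep]-1)/([\ep^{1/p}]-1)$. For $a\in\Z[1/p]\setminus\Z$, the element $[\ep^a]-1$ divides $p$ in $\A^{(2)}(C)$. Indeed it divides an element $p+\xi z=p(1+pz\,\xi/p^2)$. It follows that $t/\xi$ lies in $\A^{(2)}(C)$ and is a unit of $\B^{(2)}(C)$.

\smallskip\noindent(2) We write $\mu=\mu_{p^\infty}$, and $\Gh$ for the open unit disc around $1$ in $\G_m$. The logarithm $\Gh\to\G_a$ is an \'etale $\mu$-torsor.

\smallskip\noindent(3) \emph{Standard \'etale} means a composite of rational localizations and finite \'etale maps. Rings of integral elements are omitted from the notation. The \'etale and finite \'etale sites of an analytic pre-adic space agree with those of its diamond \cite[\S10.4]{SW}. For a cofiltered limit of spatial diamonds, the finite \'etale site and the qcqs \'etale site are the colimits of those of the terms \cite[Proposition 11.23]{Sch17}. We refer to the last fact as \emph{spreading out}.

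\section{Foundations on thickenings}\label{sec:found}

Until the end of Subsection \ref{ss:functor} we assume $\alpha\neq\infty$.

\subsection{Germs along $t=0$}

Let $A$ be a complete Tate algebra over $\B^{(2)}(C)$, not necessarily sheafy. Let $A_0$ be a ring of definition containing the image of $\A^{(2)}(C)$. Put
\[
A^{(m)}=A\langle\xi/p^m\rangle,\qquad A^\dagger=\varinjlim_mA^{(m)},\qquad\overline A=A/\overline{tA},
\]
and let $A_0^{(m)}\subseteq A^{(m)}$ be the closure of $A_0[\xi/p^m]$. We call $A^\dagger$ the \emph{germ} of $A$, and $\overline A$ its \emph{special fibre}. A morphism of germs $A^\dagger\to B^\dagger$ is represented by a morphism $A\to B^{(m)}$. If $t$ is nilpotent then $A^\dagger=A$, so this language covers finite $\alpha$ as well.

\begin{lemma}\label{lem:germ}
\begin{enumerate}[(1)]
\item If the reduction of $a\in A^\dagger$ lies in the image of $p^kA_0$, then $a\in p^kA_0^{(m)}$ for $m\gg0$.
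\item Every standard \'etale $\overline A$-algebra is the special fibre of a standard \'etale $A^{(m)}$-algebra $B$, for some $m$. For any germ $R^\dagger$ over $A^\dagger$, every $\overline A$-morphism $\overline B\to\overline R$ lifts uniquely to an $A^\dagger$-morphism $B^\dagger\to R^\dagger$.
\item Let $A\to B$ be a morphism of algebras topologically of finite type over $\B^{(2)}(C)$. If $\overline A\cong\overline B$ and $B$ has no $t$-torsion, then $A^{(m)}\cong B^{(m)}$ for $m\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $a\in A$. Then $a\in p^kA_0+\xi b$ for some $b\in A$, and $\xi b=(p^mb)(\xi/p^m)$.

(2) By (1), each element of the kernel of $A^\dagger\to\overline A$ is topologically nilpotent in some $A^{(m)}$. So this kernel is a henselian ideal, which settles the finite \'etale case. A rational subset is lifted by lifting the functions that define it. An open subset of $\Spa R$ containing $\Spa\overline R=\bigcap_m\Spa R^{(m)}$ contains some $\Spa R^{(m)}$, which gives the lifting of morphisms.

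(3) The rings are strongly noetherian \cite{Ked}, so their ideals are closed. By the open mapping theorem, $p^cB_0\subseteq\mathrm{im}(A_0)+\xi B_0$ for some $c$. Hence $p^cB_0^{(m)}\subseteq\mathrm{im}(A_0^{(m)})+p^mB_0^{(m)}$, and $A^{(m)}\to B^{(m)}$ is surjective for $m>c$. Its kernel $I$ satisfies $I=tI$, because $B^{(m)}$ has no $t$-torsion. So $I$ is killed by an element of $1+tA^{(m)}$, which becomes a unit for larger $m$.
\end{proof}

By (2), $\overline B\mapsto B^\dagger$ is a presheaf on the standard \'etale site of $\Spa\overline A$. We call $\Spa\overline B$ a \emph{standard affinoid} and $B^\dagger$ its \emph{germ ring}. The associated sheaf is denoted by $\cO$. A \emph{thickening} $\cT$ is obtained by gluing germs along open subsets of their special fibres. We write $T$ for its special fibre and view $\cO$ as a sheaf on $T_{\text{\'et}}$.

We call a thickening \emph{good} if it is locally the germ of an algebra of one of three kinds:
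\begin{itemize}
\item smooth over some $\B^{(m)}(Y)$, hence sousperfectoid \cite[\S6.3, \S11.2]{SW};
\item smooth over some $\B_\beta(Y)$ with $\beta$ finite, hence \'etale sheafy \cite[\S3.2]{Yu};
\item topologically of finite type over $\B^{(2)}(C)$, hence strongly noetherian \cite{Ked}.
\end{itemize}
On a good thickening the presheaf of germ rings is already a sheaf, and finite locally free $\cO$-modules are germs of vector bundles \cite[Theorem 8.2.22]{KL}. Goodness is preserved by products with discs.

\subsection{Connections and local systems}\label{ss:setting}

For affinoid perfectoid $Y$, let $\cY_Y$ be the thickening with germ ring $\B_{\alpha+1}(Y)$. If $Y'\to Y$ is standard \'etale, then $\cY_{Y'}\to\cY_Y$ is its \'etale lift; see \cite[\S3.1]{Yu} and \cite[\S5]{KL}. A \emph{smooth thickening over $Y$} is a thickening which is locally standard \'etale over a torus over $\cY_Y$. On such a thickening,
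\begin{equation}\label{eq:divide}
\text{multiplication by $t$ identifies $\cO/t^\alpha$ with the ideal of the special fibre.}
\end{equation}
For period rings this is \cite[Proposition 11.3.1]{SW}. In general the germ ring is locally a direct summand of the period ring of a toric tower, as in (\ref{eq:sum}) below.

We fix a smooth thickening $\cX$ over $S$, of relative dimension $d$. We also fix a \emph{parameter space} $\cV$ of one of two kinds:
\begin{enumerate}[(a)]
\item $\cV$ has germ ring $\B_\alpha(S)$, in which case we say that there are no parameters;
\item $S=\Spa C$, and $\cV$ is the germ of any adic space locally of finite type over $\B^{(2)}(C)/t^\alpha$.
\end{enumerate}
Let $U$ be \'etale over $X\times_SV$. It carries the sheaf $\cO$ of the good thickening $\cX\times_{\cY_S}\cV$. Let $\cT$ be a smooth thickening over some $Y\to S$, with an $S$-morphism $T\to X$. Then $U_T=T\times_XU$ carries the sheaf $\cO$ of $\cT\times_{\cY_S}\cV$. Each lift $f:\cT\to\cX$ of $T\to X$ gives a morphism of ringed sites $f:U_T\to U$. All morphisms to $\cX$ are taken over $\cY_S$.

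\begin{defi}
(1) A \emph{$t$-connection} on $U$ is a finite locally free $\cO$-module $E$ with an integrable connection $\nabla:E\to E\otimes\Omega_\cX\{-1\}$ relative to $\cV$. In \'etale coordinates $T_1,\dots,T_d$ on $\cX$ we have $\nabla=\sum\nabla_i\otimes dT_i/t$, where the $\nabla_i$ commute and
\[
\nabla_i(ab)=a\nabla_i(b)+t\frac{\partial a}{\partial T_i}\,b\qquad(a\in\cO,\ b\in E).
\]
The reduction of $\nabla_i$ modulo $t$ is denoted by $\vartheta_i$.

(2) A \emph{local system} on $U$ is a family of finite locally free $\cO$-modules $M_Y$ on $U_Y$, one for each affinoid perfectoid $Y\to X$, with compatible pull-back isomorphisms. They form a category $\Loc(U)$.
\end{defi}

Both notions satisfy \'etale descent in $U$. Without parameters, $U_Y$ is perfectoid and $\Loc(U)$ is the category of finite locally free $\B_\alpha$-modules on $U_v$. This is because such modules are \'etale locally free on perfectoid spaces. For finite $\alpha$ see \cite[\S3.1]{Yu}. For $\alpha=\dagger$, a descent datum along a quasi-compact $v$-cover is defined over some $\B^{(m)}$, and vector bundles over $\B^{(m)}$ satisfy $v$-descent \cite[Proposition 19.5.3]{SW}.

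If $U\to X$ factors through an \'etale $X'\to X$, then replacing $\cX$ by the lift of $X'$ changes neither notion. For local systems this follows from $Y\times_XU=(Y\times_XX')\times_{X'}U$. In local arguments we may therefore assume that $\cX$ is a torus.

With parameters, $U_Y$ need not be good. The following lemma is all that we need in its place.

\begin{lemma}\label{lem:tower}
\begin{enumerate}[(1)]
\item Let $W'\to W$ be a pro-finite-\'etale map between the special fibres of affinoid thickenings, and let $x$ be a geometric point of $W$. After replacing $W$ by an \'etale neighbourhood of $x$, a given section of $\cO$ on $W'$ comes from the germ ring, a given identity between such sections holds in the germ ring, and a given locally free module of constant rank on $W'$ is free.
\item Let $Y'\to Y$ be a $\Z_p^d$-torsor of affinoid perfectoids over $X$. For $W$ \'etale over $U_Y$ we have $\cO(W)=\cO(W\times_YY')^{\Z_p^d}$.
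\end{enumerate}
\end{lemma}

\begin{proof}
(1) The fibre of $W'$ over $x$ is the product of $x$ with a profinite set. Every \'etale cover of it is refined by a finite partition into open and closed subsets, and this refinement spreads out. It remains to note that the presheaf of germ rings takes finite disjoint unions to products.

(2) By (1), and since $\Z_p^d$ is topologically finitely generated, it suffices to treat the Banach algebras at each level $m$. So we must show that $L\widehat\otimes_{\B^{(m)}(Y)}\B^{(m)}(Y')$ has invariants $L$, for any Banach $\B^{(m)}(Y)$-module $L$. We have
\begin{equation}\label{eq:modp}
\A^{(m)}(Y)/p=(\cO^+(Y)/p)[\xi/p^m],
\end{equation}
a polynomial ring. By almost purity, $\A^{(m)}(Y')/p$ is therefore an almost faithfully flat $\Z_p^d$-torsor over this ring. Apply almost descent to a lattice of $L$ modulo $p^k$, pass to the limit over $k$, and invert $p$.
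\end{proof}

\subsection{Decompletion of toric towers}\label{ss:toric}

Assume that $\cX$ is the torus with coordinates $T_1,\dots,T_d$, and that $U$ is a standard affinoid with germ ring $A^\dagger$. Let $X_n$ be obtained from $X$ by adjoining $p^n$-th roots of the $T_i$. The limit $X_\infty\to X$ is a torsor under $\Gamma=\Z_p^d$. Put $U_n=X_n\times_XU$ for $n\leq\infty$. The lift
\[
\sigma:\cY_{X_\infty}\to\cX,\qquad T_i\mapsto[T_i^\flat],
\]
identifies the germ ring $\widehat A^\dagger$ of $U_\infty$ with the colimit of the rings
\begin{equation}\label{eq:sum}
\widehat A^{(m)}=\widehat{\bigoplus}_{a\in J}A^{(m)}T^a,\qquad J=(\Z[1/p]\cap[0,1))^d,\quad T^a=[T^\flat]^a.
\end{equation}
We take $A_0$ to contain the $T_i^{\pm1}$, and put $\widehat A_0^{(m)}=\widehat\bigoplus A_0^{(m)}T^a$. For $\gamma=(\gamma_i)\in\Gamma$ put
\[
\partial_\gamma=t\sum\gamma_iT_i\frac{\partial}{\partial T_i},\qquad\nabla_\gamma=\sum\gamma_iT_i\nabla_i .
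\]
The derivations $T_i\,\partial/\partial T_i$ are bounded and kill $\xi$, and $t\in p^mA_0^{(m)}$. Hence $\partial_\gamma A_0^{(m)}\subseteq p^3A_0^{(m)}$ for $m\gg0$. We always take $m$ this large. The action of $\Gamma$ is then
\[
\gamma(bT^a)=[\ep^{\langle a,\gamma\rangle}]\exp(\partial_\gamma)(b)\,T^a .
\]
Indeed, this formula defines a ring automorphism which is the correct one on the torus, on $\cV$ and on the special fibre, so Lemma \ref{lem:germ}(2) applies.

We call a $t$-connection \emph{small} if, for some $A_0$ and $m$, it has a basis in which all $\nabla_\gamma$ have matrices in $p^3\Mat_r(A_0^{(m)})$. Smallness persists when $m$ grows or $U$ shrinks. Passing to $U_n$, with coordinates $T_i^{1/p^n}$ and ring of definition $\bigoplus_{a\in J\cap p^{-n}\Z^d}A_0^{(m)}T^a$, replaces $\Gamma$ by $p^n\Gamma$. It leaves $\widehat A_0^{(m)}$ unchanged and preserves our condition on $m$. In particular every $t$-connection is \'etale locally small in suitable coordinates.

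For small $E$, we let $\Gamma$ act on $\sigma^*E=\widehat A^\dagger\otimes E$ by $\gamma\otimes\exp(\nabla_\gamma)$.

\begin{lemma}\label{lem:approx}
Let $\widehat B$ be a $p$-complete $p$-torsion-free ring with a continuous action of a profinite group $H$. Suppose $\widehat B=B\oplus L$, where $B$ is an $H$-stable subring or zero, and $L$ is an $H$-stable $B$-submodule. If $p$ kills $H^1(H,L/p^3)$, then every continuous cocycle $c:H\to1+p^3\Mat_r(\widehat B)$ is cohomologous to one with values in $1+p^3\Mat_r(B)$.
\end{lemma}

\begin{proof}
Suppose $c=1+p^3a+p^kb$ with $k\geq3$, where $a$ has entries in $B$ and $b$ has entries in $L$. The $L$-component of the cocycle relation shows that $b$ is an additive cocycle modulo $p^3$. So $pb(h)\equiv(h-1)y\pmod{p^3}$ for some $y\in\Mat_r(L)$. For $g=1-p^{k-1}y$ we get
\[
g^{-1}c(h)h(g)\equiv c(h)-p^{k-1}(h-1)y\equiv1+p^3a(h)\pmod{p^{k+1}},
\]
because $2k-2\geq k+1$. Iterate, and take the product of the matrices $g$.
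\end{proof}

\begin{prop}\label{prop:decomp}
\begin{enumerate}[(1)]
\item If $E$ is small, then $(\sigma^*E)^\Gamma=E^{\nabla=0}$.
\item Let $c:\Gamma\to\GL_r(\widehat A^{(m)})$ be a continuous cocycle. After passing to some $U_n$, the semilinear representation defined by $c$ is isomorphic to $\sigma^*E$ for a small $t$-connection $E$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $E_0$ be the $A_0^{(m)}$-lattice spanned by the given basis. Let $a\in J$ have $a_i\neq0$, and let $\gamma$ be the $i$-th basis vector of $\Gamma$. On $E_0T^a$ we have $\gamma-1\equiv[\ep^{a_i}]-1\pmod{p^3}$, and $[\ep^{a_i}]-1$ divides $p$. Hence there is a $\Gamma$-equivariant endomorphism $\beta$ of $E_0T^a$ with
\begin{equation}\label{eq:beta}
\beta(\gamma-1)=(\gamma-1)\beta=p .
\end{equation}
So only the summand $a=0$ has invariants. There $\exp(\nabla_\gamma)-1$ is the product of $\nabla_\gamma$ and an invertible operator.

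(2) After passing to $U_n$ we have $c\equiv1\pmod{p^3}$. Apply (\ref{eq:beta}) to the trivial connection. It shows that $p$ kills $H^1(\Gamma,L/p^3)$ for $L=\widehat\bigoplus_{a\neq0}A_0^{(m)}T^a$. By Lemma \ref{lem:approx} we may assume that $c$ takes values in $1+p^3\Mat_r(A_0^{(m)})$. Then $\Gamma$ acts on $(A_0^{(m)})^r$ by operators congruent to $1$ modulo $p^3$. Their logarithms
\[
\nabla_\gamma=\log\gamma=\lim_k(\gamma^{p^k}-1)/p^k
\]
commute, are divisible by $p^3$, and satisfy the Leibniz rule for $\partial_\gamma$. They define the required $E$.
\end{proof}

\section{Parallel transport}\label{sec:transport}

We keep the setting of Subsection \ref{ss:setting}.

\subsection{Spectral covers}

Let $\mathbf T^*\to U$ be the total space of the pull-back of $\Omega_{X/S}\{-1\}$. Given coordinates $T_i$, we write its points as $\sum\eta_i\,dT_i/t$.

A \emph{spectral cover} is a closed subset $Z\subseteq\mathbf T^*$ which, \'etale locally on $U$, is the zero set of finitely many polynomials in $\eta$, among them a monic polynomial in each single variable $\eta_i$. We regard $Z$ as a diamond, so no scheme structure is involved, and write $\pi:Z\to U$ for the projection.

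For a $t$-connection $E$, let $Z(E)$ be the set of joint eigenvalues of the $\vartheta_i$. It is the spectral cover defined by the maximal minors $h_j$ of the matrix $(\eta_1-\vartheta_1\mid\dots\mid\eta_d-\vartheta_d)$. These minors generate the Fitting ideal of $E/t$ over the polynomial ring, so $h_j(\vartheta)=0$. We say that $E$ is \emph{supported on $Z$} if $Z(E)\subseteq Z$.

\begin{lemma}\label{lem:finite}
Let $W\to U$ be a morphism from the special fibre of a thickening. \'Etale locally on $W$, every $\mu$-torsor on $Z_W$ is trivial, and every locally constant function on $Z_W$ is pulled back from a local section of the corresponding sheaf on $U$. The same holds for $Z\times_UZ'$, and $(\pi\times\pi')_*\Z=\pi_*\Z\otimes\pi'_*\Z$.
\end{lemma}

\begin{proof}
The fibre of $Z$ over a geometric point is a finite disjoint union of copies of that point. The assertions are clear there, and they spread out.
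\end{proof}

\subsection{Functional calculus on a tube}

Fix \'etale coordinates $T_i$ on $\cX$, a smooth thickening $\cT$ and a morphism $f:\cT\to\cX$. Let $W$ be a standard affinoid \'etale over $U_T$, with germ ring $R^\dagger$. We assume that $W$ maps to a standard affinoid over $U$ on which $E$ is free.

Let $\D_N^d$ be the polydisc $|w_i|\leq|p|^{-N}$, where $N\geq0$. By Lemma \ref{lem:germ}(2), there is a unique morphism
\[
f_w:\cT\times\D^d_N\to\cX,\qquad T_i\mapsto f^*T_i+tw_i,
\]
with the same reduction as $f$. The free $R\langle p^Nw\rangle^\dagger$-module $\cE_N=f_w^*E$ carries commuting $R^\dagger$-linear operators
\[
D_i(a\cdot f_w^*b)=\frac{\partial a}{\partial w_i}\,f_w^*b+a\,f_w^*(\nabla_ib).
\]
Their reductions are $\partial/\partial w_i+\vartheta_i$, where the matrices $\vartheta_i$ do not depend on $w$.

Choose $l\geq0$ such that the matrices $p^l\vartheta_i$ have entries in the image of $R_0$. Lift the $h_j$ to $R^\dagger[\eta]$, and put
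\[
\cO_Z=\varinjlim_{k,m}R^{(m)}\langle p^l\eta_i,\ h_j/p^k\rangle .
\]
The spectra of these rings are rational subsets with intersection $Z(E)_W$. So $\cO_Z$ is the ring of germs of functions along $Z(E)_W$, and it does not depend on the choices. By spreading out, idempotents and sections of finite \'etale covers extend uniquely from $Z(E)_W$ to $\cO_Z$.

\begin{lemma}\label{lem:calculus}
The map $\varphi\mapsto\varphi(D)$ extends by continuity from $R^\dagger[\eta]$ to $\cO_Z$, each $\varphi(D)$ being an $R^\dagger$-linear operator on $\cE_N$ for all $N\gg0$. It is additive and multiplicative. It is compatible with changing $N$, with horizontal maps, with base change in $(\cT,W,\cV)$, and with translations in $w$. Moreover
\begin{equation}\label{eq:comm}
\varphi(D)\,w_i-w_i\,\varphi(D)=\frac{\partial\varphi}{\partial\eta_i}(D).
\end{equation}
\end{lemma}

\begin{proof}
Fix $k$. The operator $h_j(D)$ is a differential operator in $w$ of finite order, with matrix coefficients. Since $h_j(\vartheta)=0$, its reduction is
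\[
\sum_{I\neq0}\frac{(\partial^Ih_j)(\vartheta)}{I!}\Big(\frac{\partial}{\partial w}\Big)^I .
\]
The coefficients in this sum do not depend on $N$, while $\partial/\partial w_i$ is divisible by $p^N$ on $R_0^{(m)}\langle p^Nw\rangle$. Take first $N$ large and then $m$ large, and apply Lemma \ref{lem:germ}(1) to the coefficients of $D_i$ and of $h_j(D)$. We find that $p^lD_i$ and $h_j(D)/p^k$ preserve the lattice $R_0^{(m)}\langle p^Nw\rangle^r$. These operators commute, so the action of polynomials extends continuously to $R^{(m)}\langle p^l\eta_i,h_j/p^k\rangle$.

Polynomials are dense in this ring, and all the remaining assertions hold for polynomials. For a horizontal map $E\to E'$, one uses germs along $Z(E\oplus E')$.
\end{proof}

\begin{lemma}\label{lem:idem}
If $E$ is supported on $Z$, then $\pi_*\Z$ acts on $E$ by horizontal endomorphisms $\chi\mapsto\chi_E$, naturally in $E$, and $\chi(D)=f_w^*\chi_E$. This action is compatible with tensor products and with pull-backs, through the addition map and the codifferential respectively.
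\end{lemma}

\begin{proof}
Let $\chi$ be an idempotent. Its derivatives vanish, so by (\ref{eq:comm}) the operator $\chi(D)$ commutes with the $w_i$. It is therefore linear over the functions on the tube. For $f=\id_\cX$, define $\chi_E$ as its restriction to $w=0$. By base change, the restriction to $w=0$ is $f^*\chi_E$ for every $f$. By translation, the restriction to any section $w=v$ is $f_v^*\chi_E$. Applying this over $\cT\times\D_N^d$ to the universal section gives $\chi(D)=f_w^*\chi_E$. Since $\chi(D)$ commutes with the $D_i$, the endomorphism $\chi_E$ is horizontal.

At a geometric point, $\chi_E$ is the projector $\chi(\vartheta)$ onto the generalized eigenspaces on which $\chi=1$. By naturality, $\chi_E$ commutes with every horizontal idempotent. Two commuting idempotents that agree at all geometric points are equal. So $\chi_E$ is the only horizontal idempotent with these fibres. This proves independence of the coordinates and both compatibilities.
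\end{proof}

Roots of unity lift uniquely from $C$ to $\B_\alpha(C)$. Hence $\mu_Z:=\pi_*\mu$ acts on $E$ by horizontal automorphisms. By Lemma \ref{lem:finite}, $\mu(Z_W)$ acts on $f^*E$.

Now let $g:\cT\to\cX$ have the same reduction as $f$. By (\ref{eq:divide}) we can put $v_i=(g^*T_i-f^*T_i)/t\in R^\dagger$. The function
\[
\delta(f,g)=\sum\overline v_i\eta_i
\]
on $\mathbf T^*_W$ does not depend on the coordinates. For a third morphism $h$ we have $\delta(f,g)+\delta(g,h)=\delta(f,h)$.

\begin{defi}
A \emph{branch} for $(f,g)$ is a section $e\in\Gh(Z_W)$ with $\log e=\delta(f,g)$.
\end{defi}

Branches exist \'etale locally on $W$ by Lemma \ref{lem:finite}, and two of them differ by an element of $\mu(Z_W)$. For $n\gg0$ we have $e^{p^n}=\exp(p^n\delta(f,g))$. So $e$ extends uniquely to $\widetilde e\in\cO_Z$ with
\[
\widetilde e^{\,p^n}=\exp\Big(p^n\sum v_i\eta_i\Big).
\]
Differentiating gives $\partial\widetilde e/\partial\eta_i=v_i\widetilde e$. Then (\ref{eq:comm}) becomes $\widetilde e(D)(w_i-v_i)=w_i\,\widetilde e(D)$. Therefore $\widetilde e(D)$ induces an isomorphism
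\[
P(f,g;e):\ g^*E=\cE_N/(w-v)\ \longrightarrow\ \cE_N/(w)=f^*E,
\]
which we call \emph{parallel transport}.

To state its properties, let $\D$ be the closed unit disc with coordinate $s$. Let $F:\cT\times\D\to\cX$ be a morphism whose reduction is independent of $s$, and put $f=F|_{s=0}$. Write $F^*T_i=f^*T_i+tv_i(s)$. Then $F^*E$ has a connection in the variable $s$, given by
\[
\nabla_s(F^*b)=\sum v_i'(s)\,F^*(\nabla_ib).
\]
By the chain rule it does not depend on the coordinates.

\begin{prop}\label{prop:transport}
\begin{enumerate}[(1)]
\item Parallel transport is natural in $E$ and commutes with base change. For $\zeta\in\mu(Z_W)$ we have
\[
P(f,f;\zeta)=\zeta,\qquad P(f,g;e)\,P(g,h;e')=P(f,h;ee').
\]
In particular $P(f,g;\zeta e)=\zeta P(f,g;e)=P(f,g;e)\zeta$.
\item Let $e$ be a branch for $(f,F)$ over $W\times\D$ with $e|_{s=0}=1$. Then $P(f,F;e)$ is the unique isomorphism $F^*E\to f^*E$ which takes $\nabla_s$ to $\partial/\partial s$ and is the identity at $s=0$.
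\end{enumerate}
\end{prop}

\begin{proof}
(1) The tube of $g$ is the tube of $f$ translated by $v$, and the extension of $ee'$ is $\widetilde e\,\widetilde e'$. So the assertions follow from Lemmas \ref{lem:calculus} and \ref{lem:idem}.

(2) For small $|s|$ the series $\exp\delta(f,F)$ converges and is a branch. Its ratio with $e$ is locally constant and equals $1$ at $s=0$. Since $Z_W$ is quasi-compact, the two branches agree on a smaller disc. There $\widetilde e(D)=\exp(\sum v_iD_i)$, so
\[
P(f,F;e)(F^*b)=\sum_I\frac{v(s)^I}{I!}\,f^*(\nabla^Ib).
\]
Termwise differentiation shows that this map is horizontal. Horizontality is an identity between matrices over some $R^{(m)}\langle s\rangle$, and restriction of power series to a smaller disc is injective. So the identity holds on all of $\D$. Uniqueness holds because a linear differential equation over a $\Q$-algebra has only one power series solution with a given initial value.
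\end{proof}

\subsection{Independence of coordinates}

\begin{prop}\label{prop:indep}
\begin{enumerate}[(1)]
\item $P(f,g;e)$ does not depend on the coordinates.
\item Let $e,e',e''$ be branches on $Z(E)$, $Z(E')$ and $Z(E\otimes E')$. Let $\zeta$ be the $\mu$-valued function $e''(\eta+\eta')/e(\eta)e'(\eta')$ on $Z(E)\times_UZ(E')$. Then
\[
P_{E\otimes E'}(f,g;e'')=\zeta\circ\big(P_E(f,g;e)\otimes P_{E'}(f,g;e')\big).
\]
\item Let $\phi:\cX'\to\cX$ be a morphism of smooth thickenings over $S$, and let $f,g:\cT\to\cX'$ have the same reduction. Let $e$ be a branch for $(\phi f,\phi g)$ on $Z(E)$, and $e'$ a branch for $(f,g)$ on $Z(\phi^*E)$. Then, with $\zeta=(e'\circ d\phi)/e$,
\[
P_{\phi^*E}(f,g;e')=\zeta\circ P_E(\phi f,\phi g;e).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Each assertion is an equality $P'=P''$ of two isomorphisms, both compatible with base change. By Proposition \ref{prop:transport}(1) and Lemma \ref{lem:idem}, the automorphism $Q=P'P''^{-1}$ does not depend on the branches. Since branches exist \'etale locally, $Q$ is defined on all of $U_T$.

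It suffices to treat the universal pair. This is $\cT=\cX\times\D_N^d$ with coordinates $v$ on the second factor, where $f$ is the projection and $g=f_v$. In (3) we use $\cX'$ in place of $\cX$. This thickening is good. So over a standard affinoid of $U$ on which the bundles are free, $Q$ is a matrix of power series in $v$.

On a small polydisc around $v=0$, the series $\exp\delta(f,f_{sv})$ converges for $|s|\leq1$ on all the spectral covers involved. Use it for every branch, so that $\zeta=1$. By Proposition \ref{prop:transport}(2), both $P'$ and $P''$ are then the value at $s=1$ of the unique horizontal isomorphism along $F=f_{sv}$. Hence $Q=1$ on the small polydisc. As $Q$ is a power series, $Q=1$ everywhere.
\end{proof}

\section{The twisted Riemann--Hilbert correspondence}

\subsection{The gerbe and twisted connections}

For affinoid perfectoid $Y\to X$, consider the lifts $\Spa\B_2(Y)\to\cX$. They form a torsor on $X_v$ under the dual of $\Omega_{X/S}\{-1\}$. Pushing it out along the tautological covector gives a $\G_a$-torsor $\cL$ on the $v$-site of $\mathbf T^*$. A lift $f:\cY_Y\to\cX$ defines a section $\lambda_f$ of $\cL$ over $Y$, and
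\[
\lambda_g-\lambda_f=\delta(f,g).
\]
By construction, $\cL$ is additive in the covector and compatible with codifferentials.

\begin{defi}
Let $\cG$ be the $\mu$-gerbe on $\mathbf T^*$ whose objects are $\Gh$-torsors $\tau$ together with a map $\log:\tau\to\cL$ equivariant for $\log:\Gh\to\G_a$.
\end{defi}

\begin{ex}\label{ex:toric}
In the situation of Subsection \ref{ss:toric} we have $\delta(\sigma,\sigma\gamma)=\sum\gamma_iT_i\eta_i$. Suppose that $|T_i\eta_i|\leq|p|^3$ on $Z$, as is the case for $Z=Z(E)$ with $E$ small. Then there is an object $\tau_T\in\cG(Z)$ with a section $u_T$ over $Z\times_UU_\infty$ such that
\[
\log u_T=\lambda_\sigma,\qquad\gamma^*u_T=\exp\Big(\sum\gamma_iT_i\eta_i\Big)\,u_T .
\]
Any $Z$ satisfies the hypothesis after passing to some $U_n$.
\end{ex}

Torsors under $\mu$ are the same in the $v$-topology and in the \'etale topology \cite[Lemma 10.13]{Sch17}. By the example and Lemma \ref{lem:finite}, $U'\mapsto\cG(Z_{U'})$ is therefore a $\mu_Z$-gerbe on $U_{\text{\'et}}$.

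\begin{defi}\label{def:twisted}
Consider the pairs $(\tau,E)$, where $\tau\in\cG(Z_{U'})$ and $E$ is a $t$-connection on $U'$ supported on $Z$. Define the sheaf of morphisms from $(\tau,E)$ to $(\tau',E')$ as
\[
\underline{\mathrm{Isom}}(\tau,\tau')\times^{\mu_Z}\underline{\mathrm{Hom}}_\nabla(E,E').
\]
Let $\MIC_Z^\cG$ be the associated stack on $U_{\text{\'et}}$. For $Z\subseteq Z'$ it is identified with the full substack of $\MIC^\cG_{Z'}$ of objects supported on $Z$. The category $\MIC^\cG(U)$ of \emph{twisted $t$-connections} is the union of the categories $\MIC_Z^\cG(U)$.
\end{defi}

Any $\tau\in\cG(Z)$ identifies $\MIC_Z^\cG$ with the stack of ordinary $t$-connections supported on $Z$. Ranks, supports, exactness and the characteristic polynomial of the Higgs field are defined through such local identifications.

The tensor product of $(\tau,E)$ and $(\tau',E')$ is defined locally as follows. Choose $\tau''$ on $Z(E\otimes E')$ and an isomorphism $c:\tau\boxtimes\tau'\cong\mathrm{add}^*\tau''$ on $Z(E)\times_UZ(E')$, and take $(\tau'',E\otimes E')$. For two such choices, pick locally $\kappa:\tau_1''\cong\tau_2''$ and write $\kappa c_1=\zeta c_2$. The morphism $(\kappa,\zeta^{-1})$ identifies the two results. It does not depend on $\kappa$, by Lemma \ref{lem:idem}, so the local definitions glue. Pull-back along $\phi:\cX'\to\cX$ is defined in the same way, with $d\phi$ in place of the addition map.

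\subsection{Construction of the functor}\label{ss:functor}

Let $(\tau,E)$ be a pair over $U$, and let $Y\to X$ be affinoid perfectoid. \'Etale locally on $U_Y$ we can choose a lift $f:\cY_Y\to\cX$, together with a section $u$ of $\tau$ over the pull-back of $Z$ such that $\log u=\lambda_f$. The lift exists by Lemma \ref{lem:germ}(2), and the section by Lemma \ref{lem:finite}.

If $(g,u')$ is a second choice, then $u'/u$ is a branch for $(f,g)$. By Propositions \ref{prop:transport}(1) and \ref{prop:indep}(1), the modules $f^*E$ glue to a finite locally free module $\Phi_\tau(E)_Y$ with isomorphisms
\[
\iota_{f,u}:f^*E\cong\Phi_\tau(E)_Y,\qquad\iota_{g,u'}=\iota_{f,u}\circ P(f,g;u'/u).
\]
This is compatible with pull-back in $Y$, so $\Phi_\tau(E)$ is a local system.

The construction is functorial in $E$ and in $\tau$. Since $\iota_{f,\zeta u}=\iota_{f,u}\circ\zeta$, a section $\zeta$ of $\mu_Z$ induces the same automorphism whether it acts on $\tau$ or on $E$. By descent we obtain a functor
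\[
\Phi:\MIC^\cG(U)\longrightarrow\Loc(U).
\]

\begin{lemma}\label{lem:local}
In the situation of Subsection \ref{ss:toric}, let $E$ be small. Then $\iota_{\sigma,u_T}$ identifies $\Phi_{\tau_T}(E)_{X_\infty}$ with $\sigma^*E$, and the natural action of $\Gamma$ with $\gamma\otimes\exp(\nabla_\gamma)$.
\end{lemma}

\begin{proof}
For $b\in E$, the element $\gamma$ sends $\sigma^*b$ to $P(\sigma,\sigma\gamma;\gamma^*u_T/u_T)((\sigma\gamma)^*b)$. Join $\sigma$ to $\sigma\gamma$ by the path
\[
F^*T_i=\exp(st\gamma_i)\,\sigma^*T_i .
\]
On $A^\dagger$ we have $F^*=\sigma^*\circ\exp(s\partial_\gamma)$, by Lemma \ref{lem:germ}(2). Also $\nabla_s(F^*b)=F^*(\nabla_\gamma b)$. Hence $F^*b\mapsto\sigma^*(\exp(s\nabla_\gamma)b)$ is a horizontal isomorphism which is the identity at $s=0$. By Proposition \ref{prop:transport}(2), it is the parallel transport for the branch $\exp(s\sum\gamma_iT_i\eta_i)$. Now set $s=1$.
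\end{proof}

\subsection{Proof of Theorem \ref{thm:RH}}

We prove the following more general statement, which allows parameters.

\begin{theo}\label{thm:general}
For $\alpha\neq\infty$, the functor $\Phi:\MIC^\cG(U)\to\Loc(U)$ is an equivalence. It preserves ranks and tensor products, and it preserves and reflects exact sequences. It commutes with pull-back in $\cX$ and with change of $S$, $\cV$ and $\alpha$.
\end{theo}

\begin{proof}
We first work locally, with $\cX$ a torus. The functor sending $M$ to $M_{X_\infty}$ with its $\Gamma$-action is fully faithful. Indeed, for any $Y\to X$, an equivariant map over $X_\infty$ pulls back to an invariant map over the $\Gamma$-torsor $Y\times_XX_\infty$. By Lemma \ref{lem:tower}(2) it descends uniquely to $Y$.

\emph{Full faithfulness.} This can be checked on stalks at the geometric points of $U$. So we may assume that the two objects are $(\tau_T,E)$ and $(\tau_T,E')$, with $E$ and $E'$ small. By Lemmas \ref{lem:local} and \ref{lem:tower}(1), a germ of a morphism between their images is a $\Gamma$-invariant element of $\sigma^*\underline{\mathrm{Hom}}(E,E')$ over some neighbourhood. By Proposition \ref{prop:decomp}(1), this is the same as a germ of a horizontal map $E\to E'$.

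\emph{Essential surjectivity.} Let $M$ be a local system and $x$ a geometric point of $U$. Apply Lemma \ref{lem:tower}(1) to $U_\infty$, $U_\infty\times\Gamma$ and $U_\infty\times\Gamma^2$. After shrinking $U$ around $x$, the module $M_{X_\infty}$ is free, and $\Gamma$ acts through a continuous cocycle with values in some $\GL_r(\widehat A^{(m)})$. By Proposition \ref{prop:decomp}(2) and Lemma \ref{lem:local}, on some $U_n$ there is a small $E$ with an equivariant isomorphism $M_{X_\infty}\cong\Phi_{\tau_T}(E)_{X_\infty}$. Hence $M\cong\Phi_{\tau_T}(E)$ there.

Thus $M$ has preimages on an \'etale cover of $U$. By full faithfulness they are canonically isomorphic on overlaps. So their supports glue to a spectral cover $Z$, and the preimages glue in $\MIC_Z^\cG$.

\emph{Compatibilities.} Locally $\Phi_\tau(E)_Y$ is a pull-back of $E$, and exactness of a short sequence of vector bundles can be tested at geometric points. This gives the assertions on ranks and exactness. The construction commutes with change of $S$, $\cV$ and $\alpha$, because the functional calculus does. For tensor products, use the map
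\[
\iota_{f,u}(b)\otimes\iota_{f,u'}(b')\longmapsto\iota_{f,u''}\big(\zeta(b\otimes b')\big),\qquad\text{where }c(u\boxtimes u')=\zeta\cdot\mathrm{add}^*u''.
\]
It is independent of $f,u,u',u''$ by Proposition \ref{prop:indep}(2). The formula respects the unit, the symmetry and the associativity. Pull-backs are treated in the same way, using Proposition \ref{prop:indep}(3).
\end{proof}

Taking $U=X$ without parameters and $\RH=\Phi^{-1}$ proves Theorem \ref{thm:RH} for $\alpha\neq\infty$. For $\alpha=\infty$, the objects on either side are compatible systems of objects modulo the powers of $t$. The gerbe and the support are the same at every level, so we may pass to the limit.\qed

\subsection{Proof of Corollary \ref{cor:proper}}

We use the primitive comparison theorem \cite[Theorem 3.17]{Sch13}. For any proper rigid space $Z$ over a complete algebraically closed extension $L$ of $\Q_p$, possibly singular, it gives
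\begin{equation}\label{eq:primitive}
H^i(Z,\Z_p)\otimes_{\Z_p}L\cong H^i_v(Z,\G_a).
\end{equation}

Let $x_0\in X(C)$ be the reduction of the chosen point. Let $Z$ be the support of a twisted or untwisted $t$-connection, or a fibre product over $X$ of such supports. It is a proper rigid space. Let $Z_0$ be its fibre over $x_0$. Each connected component of $Z$ meets $Z_0$. Indeed, the total multiplicity of the eigenvalues in that component is the rank of a projector, so it is constant on $X$.

It follows that torsors under $\G_a$ or $\Gh$ on $Z$ that are trivialized on $Z_0$ have no non-trivial automorphisms. They are classified by relative $H^1$. By (\ref{eq:primitive}) and the five lemma, we can form
\[
H^1_v(Z,Z_0;\G_a)=H^1(Z,Z_0;\Z_p)\otimes_{\Z_p}C\xrightarrow{\ \id\otimes\mathrm{Exp}\ }H^1_v(Z,Z_0;\Gh).
\]
This map is an additive section of $\log$, functorial in $(Z,Z_0)$.

The chosen lift of $x_0$ trivializes $\cL$ on $Z_0$. The image of the resulting class is an object $\tau_Z\in\cG(Z)$ with a trivialization on $Z_0$, unique up to unique isomorphism. By functoriality and additivity, the objects $\tau_Z$ are compatible with inclusions of supports and with the addition maps. All coherence conditions hold because there are no automorphisms. Therefore $E\mapsto(\tau_{Z(E)},E)$ is an exact tensor equivalence from $t$-connections to $\MIC^\cG(X)$. Now apply Theorem \ref{thm:RH}.\qed

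\section{Moduli spaces}

In this section $\cX$ is smooth over $\B_{\alpha+1}(C)$ and $X$ is proper.

\subsection{Splitting the gerbe over the Hitchin base}

Let $Z_\cA$ be the closed subspace of the twisted cotangent bundle over $X\times\cA$ on which
\[
\eta^r+a_1\eta^{r-1}+\dots+a_r=0\quad\text{in }\mathrm{Sym}^r(\Omega_X\{-1\}).
\]
The coefficient of $(dT_i/t)^r$ is a monic polynomial in $\eta_i$. So $Z_\cA$ is a spectral cover, and $q:Z_\cA\to\cA$ is proper. A symmetric algebra over a field is a domain. Hence a Higgs field with characteristic polynomial $a$ has support exactly $Z_a$. The map $q$ need not be flat, and the next proof does not need it to be.

\begin{prop}\label{prop:split}
There is an \'etale cover $\cA'\to\cA$ such that $\cG(Z_{\cA'})$ is non-empty.
\end{prop}

\begin{proof}
By Example \ref{ex:toric}, the gerbe has a class in $H^2_{\text{\'et}}(Z_\cA,\mu)$. We must show that its image in $R^2q_*\mu$ vanishes. The stalk at a geometric point $a:\Spa(L,L^+)\to\cA$ is $H^2(Z_a,\mu)$, by \cite[Proposition 2.6.1]{Hub}.

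We may assume $L^+=\cO_L$. Indeed, let $j$ be the inclusion into $Z_a$ of the fibre over $\Spa(L,\cO_L)$. The preimage under $j$ of a strict localization is non-empty and strictly local, so $Rj_*\mu=\mu$.

Now $Z_a$ is a proper rigid space over $L$. By (\ref{eq:primitive}), the class of $\cL$ on $Z_a$ is a finite sum $\sum c_k\otimes l_k$ with $c_k\in H^1(Z_a,\Z_p)$ and $l_k\in L$. Choose $u_k\in\Gh(L)$ with $\log u_k=l_k$. Push $c_k$ out along the map $\Z_p\to\Gh$ that sends $1$ to $u_k$. The product of the resulting torsors is an object of $\cG(Z_a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moduli}]
The Hitchin map on $\M_{\B_\alpha}$ sends $M$ to the characteristic polynomial of the Higgs field of $\RH(M)$. By Proposition \ref{prop:decomp} and Lemma \ref{lem:local}, it is computed by the logarithm of the $\Gamma$-action on a toric tower, as in \cite{HeuM}.

The groupoid of trivializations of a $\mu$-gerbe, when non-empty, is a torsor under the groupoid of $\mu$-torsors. So Proposition \ref{prop:split} shows that $\cH$ is an \'etale locally trivial $\cP$-torsor. It depends only on $\cX/t^2$, since $\cL$ does.

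A $\mu$-torsor $Q$ on $Z_a$ gives a $\mu_{Z_a}$-torsor on $X_S$, by Lemma \ref{lem:finite}. We can twist by it any $t$-connection $E$ with characteristic polynomial $a$. This defines the action of $\cP$, and Definition \ref{def:twisted} gives canonical isomorphisms $(Q\cdot\tau,E)\cong(\tau,Q\cdot E)$. Since $\Phi$ commutes with base change in $S$, the rule $(\tau,E)\mapsto\Phi_\tau(E)$ defines a morphism
\[
\cH\times^\cP\M_{\dR,\alpha}\longrightarrow\M_{\B_\alpha}
\]
over $\cA$. Over $\cA'$ a section $\tau$ of $\cH$ identifies it with $\Phi_\tau$, which is an isomorphism by Theorem \ref{thm:RH}. Both sides are stacks for the \'etale topology, so the morphism is an isomorphism.
\end{proof}

\subsection{Families of representations}

We now take $\alpha=\dagger$ and use the notation of Theorem \ref{thm:analytic}. The ring $\B_\dagger(C)$ is henselian along $t$, so the inclusion $K\subseteq C$ lifts to it. Let $\cX$ be the germ of the base change of $X_0$. Let $\widetilde X\to X$ be the universal pro-finite-\'etale cover, pointed over $x_0$. It is a $\Pi$-torsor.

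\begin{lemma}\label{lem:family}
The representation $\rho$ defines a local system $M_\rho$ with parameters in the germ of $V_0\times\cD^{(2)}$, trivialized at $x_0$. Its restriction to a point $z\in V_0(\Lambda)$, for $\Lambda$ an Artinian local $C$-algebra, is the $v$-bundle $\rho_z\otimes_C\cO$ obtained by descent from $\widetilde X$.
\end{lemma}

\begin{proof}
Let $O_0$ be a ring of definition of $\cO(V_0)$. It is a topologically free $\Z_p$-module. Choose an open normal subgroup $H\subseteq\Pi$ with $\rho(H)\subseteq1+p^3\Mat_r(O_0)$. For affinoid perfectoid $Y\to X$, put $\widetilde Y=Y\times_X\widetilde X$ and $L=\A^{(2)}(\widetilde Y)\widehat\otimes_{\Z_p}O_0$.

By (\ref{eq:modp}) and almost purity, $H^1(H,L/p^3)$ is almost zero and
\[
L[1/p]^H=\B^{(2)}(\widetilde Y/H)\widehat\otimes\cO(V_0).
\]
Since $p$ is a unit multiple of $[p^\flat]$ in $\A^{(2)}(C)$, it kills this $H^1$. By Lemma \ref{lem:approx} with $B=0$, the module $L[1/p]^r$, with the action twisted by $\rho$, has an $H$-invariant basis.

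Its $H$-invariants therefore form a free module with a descent datum for the finite \'etale cover $\widetilde Y/H\to Y$. This defines $(M_\rho)_Y$. An invariant basis remains one after base change in $Y$ or in $V_0$, which proves the compatibilities. The base point of $\widetilde X$ gives the trivialization.
\end{proof}

\begin{lemma}\label{lem:deform}
Let $\rho_0:\Pi\to\GL_r(C)$ be continuous, and let $\Lambda$ be an Artinian local $C$-algebra. Then $\rho'\mapsto\rho'\otimes_C\cO$ is an equivalence from the set of continuous lifts of $\rho_0$ to $\Lambda$ to the groupoid of deformations of $\rho_0\otimes\cO$ to a locally free $\Lambda\otimes\cO$-module on $X_v$, framed at $x_0$.
\end{lemma}

\begin{proof}
By \cite[Proposition 4.9]{HeuL} we have $H^0(\widetilde X,\cO)=C$ and $H^1_v(\widetilde X,\cO)=0$. By induction on the length of $\Lambda$, every deformation is free on $\widetilde X$, and its sections there form a free $\Lambda$-module of rank $r$. The frame gives a basis of this module. The functions on $\widetilde X\times\Pi$ are the continuous maps $\Pi\to C$. So the descent datum is a continuous homomorphism $\Pi\to\GL_r(\Lambda)$. This construction is inverse to the given one.
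\end{proof}

\subsection{Proof of Theorem \ref{thm:analytic}}

The stack $\R_\Hod$ is locally of finite type and has affine diagonal. We use relative GAGA: for a projective scheme over a strongly noetherian Tate ring $A$, analytification is an equivalence on coherent sheaves (\cite[Ch.~II, \S9]{FK}, \cite[\S6]{Zav}). Thus an analytic family of framed $\lambda$-connections over $\Spa A$ is the same as a morphism $\operatorname{Spec}A\to\R_\Hod$. \'Etaleness of a morphism to the stack is tested after base change to a smooth chart.

\smallskip\noindent\emph{Construction of $\RH$.}
By Theorem \ref{thm:general} and Lemma \ref{lem:family}, $M_\rho$ corresponds to a twisted $t$-connection on $X\times V_{0,C}$. Its characteristic polynomial is a morphism of rigid spaces $V_{0,C}\to\cA$. By Proposition \ref{prop:split}, there is an \'etale cover $V\to V_{0,C}$ and an object $\tau\in\cG(Z_V)$.

Let $f_0:\cY_{\Spa C}\to\cX$ be the section given by $x_0$. After refining $V$, Lemma \ref{lem:finite} provides a section $u_0$ of $\tau$ over the fibre of $Z_V$ at $x_0$, with $\log u_0=\lambda_{f_0}$. We may take $V$ to be a finite disjoint union of standard affinoids. Lift it to an \'etale morphism $\cV\to V_0\times\cD^{(m)}$. Its image is open and contains the special fibre, so it is surjective once $m$ is large.

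On the germ of $\cX\times\cV$ we now have $M_\rho=\Phi_\tau(E)$ for an ordinary $t$-connection $E$. The isomorphism $\iota_{f_0,u_0}$ frames $E$ at $x_0$. Since $X\times V$ is quasi-compact and quasi-separated, the bundle $E$, its connection and its frame are defined at some finite level $m$. This gives
\[
\RH:\cV\longrightarrow\R_\Hod\times_{\A^1}\cD^{(m)}.
\]

\smallskip\noindent\emph{\'Etaleness at $t=0$.}
Assume that $\rho$ is universal. Let $z\in V(C)$, and let $\Lambda$ be an Artinian local $C$-algebra. The space $\Spa\Lambda$ is an admissible parameter space, and it has the same diamond as $\Spa C$. So every $\Lambda$-point of $V$ centred at $z$ pulls $(Z_V,\tau,u_0)$ back to the same triple $(Z_z,\tau_z,u_{0,z})$. We obtain equivalences between
\begin{enumerate}[(i)]
\item the $\Lambda$-points of $V$ centred at $z$;
\item the continuous lifts of $\rho_z$ to $\Lambda$;
\item the framed deformations of $\rho_z\otimes\cO$ to $\Lambda$;
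\item the framed deformations of the Higgs bundle $E_z$ to $\Lambda$.
\end{enumerate}
The first equivalence holds because $\rho$ is universal and $V\to V_{0,C}$ is \'etale. The second is Lemma \ref{lem:deform}. The third is Theorem \ref{thm:general} for the parameter space $\Spa\Lambda$, since an infinitesimal deformation does not change the support. As $\Phi$ commutes with change of parameters, the composite from (i) to (iv) is the map induced by $\RH$. So the special fibre of $\RH$ is formally \'etale at every $C$-point, and hence \'etale.

\smallskip\noindent\emph{\'Etaleness near $t=0$.}
Choose a smooth affine chart of $\R_\Hod\times_{\A^1}\operatorname{Spec}\B^{(m)}(C)$ which covers the image of $\RH$, and let $\mathcal Q$ be its analytification. Let $\cW\to\mathcal Q$ be the base change of $\RH$. Then $\cW\to\cV$ is smooth and surjective. Hence $\cW$ is flat over $\cD^{(m)}$, and it has no $t$-torsion.

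The map $W\to Q$ of special fibres is \'etale. Locally on $W$, Lemma \ref{lem:germ}(2) lifts it to an \'etale map $\mathcal Q'\to\mathcal Q$. The same lemma factors the germ of $\cW\to\mathcal Q$ through a morphism $\cW\to\mathcal Q'$ which is an isomorphism on special fibres. By Lemma \ref{lem:germ}(3), this morphism is an isomorphism of germs.

Thus $\cW\to\mathcal Q$ is \'etale on an open neighbourhood of $W$. The image of this neighbourhood in $\cV$ is open and contains $V$. Since $\cV$ is quasi-compact, the image is all of $\cV$ after increasing $m$. So $\RH$ is \'etale.

Finally, take the fibre over a classical point $y$ with $t(y)\neq0$ and divide the connection by $t(y)$. This gives the \'etale morphism $\cV_y\to\R_{\dR,C_y}^{\mathrm{an}}$.\qed

\begin{thebibliography}{LMNQW24}
\bibitem[AGT16]{AGT} A.~Abbes, M.~Gros, T.~Tsuji. \emph{The $p$-adic Simpson correspondence}. Ann.\ of Math.\ Stud.\ 193, 2016.
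\bibitem[ALRS26]{ALRS} J.~Ansch\"utz, A.-C.~Le Bras, J.~E.~Rodr\'iguez Camargo, P.~Scholze. Rational analytic prismatization. arXiv:2610.27918.
\bibitem[BC08]{BC} L.~Berger, P.~Colmez. Familles de repr\'esentations de de Rham et monodromie $p$-adique. \emph{Ast\'erisque} 319, 2008.
\bibitem[Bha26]{Bha} B.~Bhatt. Non-abelian $p$-adic Hodge theory and stacks. arXiv:2611.13877.
\bibitem[CLWYZ26]{CLWYZ} Z.~Chen, R.~Liu, Y.~Wang, J.~Yu, X.~Zhu. A $p$-adic Riemann--Hilbert correspondence over Robba rings. arXiv:2610.21065.
\bibitem[Fal05]{Fal} G.~Faltings. A $p$-adic Simpson correspondence. \emph{Adv.\ Math.} 198, 2005.
\bibitem[FK18]{FK} K.~Fujiwara, F.~Kato. \emph{Foundations of rigid geometry I}. EMS, 2018.
\bibitem[Heu22a]{HeuL} B.~Heuer. Line bundles on rigid spaces in the $v$-topology. \emph{Forum Math.\ Sigma} 10, 2022.
\bibitem[Heu22b]{HeuM} B.~Heuer. Moduli spaces in $p$-adic non-abelian Hodge theory. arXiv:2207.13819.
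\bibitem[Heu24]{Heu24} B.~Heuer. A geometric $p$-adic Simpson correspondence in rank one. \emph{Compos.\ Math.} 160, 2024.
\bibitem[Heu25]{Heu25} B.~Heuer. A $p$-adic Simpson correspondence for smooth proper rigid varieties. \emph{Invent.\ Math.} 240, 2025.
\bibitem[HX24]{HX} B.~Heuer, D.~Xu. $p$-adic non-abelian Hodge theory for curves via moduli stacks. arXiv:2402.01365.
\bibitem[Hub96]{Hub} R.~Huber. \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}. Vieweg, 1996.
\bibitem[Ked16]{Ked} K.~S.~Kedlaya. Noetherian properties of Fargues--Fontaine curves. \emph{Int.\ Math.\ Res.\ Not.}, 2016.
\bibitem[KL15]{KL} K.~S.~Kedlaya, R.~Liu. Relative $p$-adic Hodge theory: foundations. \emph{Ast\'erisque} 371, 2015.
\bibitem[LMNQW24]{LMNQW} Y.~Liu, C.~Ma, X.~Nie, X.~Qu, Y.~Wang. A stacky $p$-adic Riemann--Hilbert correspondence on Hitchin-small locus. arXiv:2409.08785.
\bibitem[LZ17]{LZ} R.~Liu, X.~Zhu. Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems. \emph{Invent.\ Math.} 207, 2017.
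\bibitem[RC26]{RC} J.~E.~Rodr\'iguez Camargo. Cartier duality for gerbes of vector bundles. arXiv:2512.24967.
\bibitem[Sch13]{Sch13} P.~Scholze. Perfectoid spaces: a survey. \emph{Current Developments in Mathematics 2012}, 2013.
\bibitem[Sch17]{Sch17} P.~Scholze. \'Etale cohomology of diamonds. arXiv:1709.07343.
\bibitem[SW20]{SW} P.~Scholze, J.~Weinstein. \emph{Berkeley lectures on $p$-adic geometry}. Ann.\ of Math.\ Stud.\ 207, 2020.
\bibitem[Sim94]{Sim94} C.~Simpson. Moduli of representations of the fundamental group of a smooth projective variety II. \emph{Publ.\ Math.\ IH\'ES} 80, 1994.
\bibitem[Wie26]{Wie} F.~Wiersig. The $p$-adic Cauchy theorem and overconvergent period sheaves. arXiv:2606.11707.
\bibitem[Yu24]{Yu} J.~Yu. On smooth adic spaces over $\B_\dR^+$ and sheafified $p$-adic Riemann--Hilbert correspondence. arXiv preprint, 2024.
\bibitem[Zav24]{Zav} B.~Zavyalov. Some foundational results in adic geometry. arXiv preprint, 2024.
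\end{thebibliography}

\end{document}
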